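\documentclass[leqno,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\gc}{\gamma_c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Freezing of log-correlated Gaussian potentials\\ in the whole complex glassy phase}
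\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gibbs measure of a logarithmically correlated Gaussian potential at complex inverse temperature, and prove that it freezes in the whole glassy phase (phase II). After renormalization it converges in law, as a holomorphic function of the inverse temperature, to a nonzero stable atomic distribution whose intensity is the critical Gaussian multiplicative chaos. This extends the freezing theorem of Madaule, Rhodes and Vargas and proves a conjecture of Lacoin, Rhodes and Vargas. The covariance may be any continuous perturbation of the logarithm and the smooth mollifier is arbitrary, which is also new at real temperature.
\end{abstract}

\noindent{\footnotesize{\bf Key words or phrases:} complex Gaussian multiplicative chaos, glassy phase, freezing, extremal process, stable laws.}

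\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a log-correlated Gaussian distribution on a domain of $\R^d$, and let $X_t$ be a regularization of $X$ at scale $e^{-t}$. We are concerned with the behaviour of $e^{\gamma X_t(x)}dx$ as $t\to\infty$. Put $\gc=\sqrt{2d}$. For $0<\gamma<\gc$, dividing by the mean leads to Kahane's multiplicative chaos \cite{Kah}. For $\gamma=\gc$, an extra factor $\sqrt t$ leads to the critical chaos $M'$ \cite{DRSV1,DRSV2}. For real $\gamma>\gc$, Madaule, Rhodes and Vargas \cite{MRV} proved, for white noise cut-offs of star scale invariant fields, that
\begin{equation}\label{intro}
t^{\frac{3\gamma}{2\gc}}\,e^{(d-\gamma\gc)t}\,e^{\gamma X_t(x)}\,dx
\end{equation}
converges in law to an atomic stable measure with intensity $M'$. Our aim is to prove that \eqref{intro} has a nonzero limit, of the same stable type, for every complex $\gamma=\alpha+i\beta$ such that
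\begin{equation}\label{phase}
\alpha>\sqrt{d/2},\qquad \alpha+|\beta|>\sqrt{2d}.
\end{equation}

Up to the symmetry $X\to-X$, the region \eqref{phase} is the glassy phase, or phase II, of the diagram found on trees by Derrida, Evans and Speer \cite{DES}. Lacoin, Rhodes and Vargas \cite{LRV} studied this diagram for log-correlated fields with independent real and imaginary parts, and conjectured a stable limit in phase II. For the exponential of a single field, convergence is known in phase I \cite{JSW,Lac1}, in phase III \cite{Lac2} and on the phase boundaries \cite{Lac2,Lac3}. Phase II is the problem left open in \cite{Lac3}. Off the real axis, the results we know in that phase concern the random energy model \cite{KK} and branching Brownian motion \cite{MRV2,HK}. We treat both the single field and the model of \cite{LRV}.

On the real axis the strongest results are those of Bertacco and Hairer. In \cite{BH1} they describe a star scale invariant field near its extreme points and refine the theorem of \cite{MRV}. In \cite{BH2} they prove freezing for mollified fields with covariance $-\ln|x-y|+L(x,y)$ under two conditions. First, $L\in H^s_{\rm loc}$ for some $s>d$. Second, the moments of the mollifier of orders $1,\dots,d-1$ vanish and the modulus of its Fourier transform has a local maximum at $0$. For $d\ge3$ this excludes all nonnegative mollifiers. We remove both conditions, and only ask that $L$ be continuous.

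When $\alpha\le\gc$ the total variation of \eqref{intro} diverges, so convergence has to come from cancellations. These are usually obtained from a martingale decomposition of the field, which is not available for a general continuous $L$. The main new step is a second moment bound (Proposition \ref{p:tight}) in which the partition function is damped by an analytic functional of the field at all scales. The cancellations then come from a complex Cameron--Martin shift, and no decomposition is needed. This bound gives tightness as a holomorphic function of $\gamma$. It therefore suffices to identify the limit jointly at several real temperatures, which we do through the extremal process.

Several ideas are borrowed. The extremal process is analysed with Bramson's barriers and entropic repulsion \cite{Bra}, in the manner of \cite{Aid,Mad,BL}; the description of its clusters is close to \cite{BL,BH1}. Our expansion in annuli is reminiscent of the concentric decomposition of \cite{BL}. Comparing fields with uniformly close covariances goes back to \cite{Kah} and is used for the same purpose in \cite{MRV,JS}. For the random energy model, the limit is described in \cite{KK} as the analytic continuation of a Poisson series. The limit theorems of \cite{MRV,BH1,BH2} are not used in the proofs.

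\section{Setup and main results}

\subsection{Fields and cut-offs}

Throughout, $\gamma=\alpha+i\beta$ and
\[
\gc=\sqrt{2d},\qquad m_t=\gc t-\frac{3}{2\gc}\ln t\quad(t\ge1).
\]
For a function $\rho$ on $\R^d$ we write $\rho_t=e^{dt}\rho(e^t\cdot)$. We work in either of two settings. The first is that of \cite{MRV}.

\medskip\noindent{\bf (S) Star scale invariant cut-offs.} Let $k$ be a continuous nonnegative covariance kernel on $\R^d$ with $k(0)=1$, $1-k(x)\le C|x|$ and compact support. After a dilation we may take the support in the unit ball. Let $(V_t(x))$ be the continuous centered Gaussian field with
\[
\E[V_s(x)V_t(y)]=\int_0^{s\wedge t}k(e^u(x-y))\,du ,
\]
and let $(\cF_t)$ be its filtration. We put $D=\R^d$ and $X_t=V_t$, and $X$ stands for the whole process. We put $\mu=M'$, the limit of the derivative martingale (Theorem \ref{t:crit}).

\medskip\noindent{\bf (M) Mollified fields.} Let $D\subset\R^d$ be open and let $X$ be a centered Gaussian distribution on $D$ with covariance
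\[
K(x,y)=\ln\frac1{|x-y|}+L(x,y),\qquad L\text{ continuous on }D\times D .
\]
Let $\rho\in C_c^\infty(\R^d)$ be real, of any sign, with $\int\rho=1$. We put $X_t=\rho_t*X$ and $\mu(dx)=e^{dL(x,x)}M'(dx)$, where $M'$ is given by the following lemma. It is known for more regular $L$ \cite{JS,JSW,Lac4}, and is proved in Section \ref{s:real}.

\begin{lemma}\label{l:crit}
Let $\rho^0\ge0$ be smooth, of unit mass and supported in the unit ball. The measures
$\sqrt{\pi t/2}\,\exp\big(\gc\,\rho^0_t*X-d\Var(\rho^0_t*X)\big)dx$
converge vaguely in probability to a measure $M'$, which has full support and does not depend on $\rho^0$.
\end{lemma}

In both settings let $Y$ be an independent copy of $X$, with cut-offs $Y_t$. Fix $\eta\in\R$ and define
\[
Z^\gamma_t(dx)=e^{dt}\,e^{\gamma(X_t(x)-m_t)+i\eta Y_t(x)}\,dx,
\qquad
\cP_\eta=\Big\{\gamma:\ \alpha>\frac{\gc}2,\ \ \alpha+\sqrt{\beta^2+\eta^2}>\gc\Big\}.
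\]
In (M), $Z_t^\gamma$ is set to zero outside compact sets which exhaust $D$ and on which $X_t$ is defined. For $\eta=0$ we recover \eqref{intro} and \eqref{phase}. The set $\cP_\eta$ is open and connected.

We say that $\xi_t\to\xi$ \emph{stably} if $\E[\Phi F(\xi_t)]\to\E[\Phi F(\xi)]$ for all bounded continuous $F$ and all bounded $\sigma(X)$-measurable $\Phi$. The limit is defined on an extension of the probability space. The \emph{exponent} of an infinitely divisible complex variable $\xi$ is the continuous function $\Psi$ with $\Psi(0)=0$ and $\E[e^{i\Re(z\xi)}]=e^{-\Psi(z)}$ for $z\in\C$.

\subsection{Results}

Fix $u>d/2$. Let $\mathcal H$ be the space of holomorphic maps from $\cP_\eta$ to $H^{-u}_{\rm loc}(D)$, with locally uniform convergence.

\begin{theorem}\label{t:main}{\bf (Complex freezing theorem)}
In settings {\rm(S)} and {\rm(M)}, the map $\gamma\mapsto Z_t^\gamma$ converges stably in $\mathcal H$ to a limit $\gamma\mapsto S^\gamma$. For every $\gamma\in\cP_\eta$ there is an exponent $\Psi_\gamma\not\equiv0$ such that, for all complex $f\in C_c^\infty(D)$,
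\begin{equation}\label{e:char}
\E\big[e^{i\Re S^\gamma(f)}\,\big|\,X\big]=\exp\Big(-\int_D\Psi_\gamma(f(x))\,\mu(dx)\Big).
\end{equation}
It satisfies
\begin{equation}\label{e:scal}
\Psi_\gamma(e^{\gamma a}z)=e^{\gc a}\,\Psi_\gamma(z),\qquad a\in\R,\ z\in\C,
\end{equation}
and it depends only on $\gamma,\eta,d$ and on $k$ or $\rho$, not on $D$ or $L$.

If $f$ is bounded and compactly supported, and its discontinuity set is a.s.\ $\mu$-null, then $Z_t^\gamma(f)$ converges stably as well, and \eqref{e:char} holds for its limit.
\end{theorem}

The limit has an atomic description.

\begin{corollary}\label{c:atom}
For each $\gamma\in\cP_\eta$ there is a finite nonzero measure $\sigma$ on the unit circle with the following property. Given $X$, let $(x_i,h_i,w_i)$ be a Poisson process with intensity $\mu(dx)\otimes e^{-\gc h}dh\otimes\sigma(dw)$. Then $S^\gamma$ has the conditional law of
\begin{equation}\label{e:atom}
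f\longmapsto\lim_{A\to\infty}\Big(\sum_{h_i>-A}e^{\gamma h_i}w_i\,f(x_i)+\mathsf b\,e^{(\gc-\gamma)A}\mu(f)\Big),
\end{equation}
where $\mathsf b=(\gamma-\gc)^{-1}\int w\,\sigma(dw)$ if $\eta=0$, and $\mathsf b=0$ if $\eta\neq0$.
\end{corollary}

The counterterm tends to zero if $\alpha>\gc$. If $\beta\ne0$, it cancels in a suitable convex combination of the truncations at $A$ and $A+\pi/|\beta|$. So in every case $S^\gamma$ is a limit of locally finite sums of Dirac masses at the points $x_i$.

The next statement, for real $\gamma$, is the conjecture of \cite{LRV}.

\begin{corollary}\label{c:LRV}
If $\eta\ne0$, then $\Psi_\gamma(z)=c\,|z|^{\gc/\alpha}$ with $0<c<\infty$. Thus, given $X$, $S^\gamma$ is a complex white noise whose variance is a positive $\frac{\gc}{2\alpha}$-stable random measure with intensity proportional to $\mu$.
\end{corollary}

On the real axis we obtain the following. It contains \cite[Theorem 2.2]{MRV}, and it is the main theorem of \cite{BH2} without the two conditions recalled in the introduction.

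\begin{corollary}\label{c:real}
Let $\eta=0$ and let $\gamma>\gc$ be real. Then $Z_t^\gamma\to S^\gamma$ stably for the vague topology. For some $C(\gamma)\in(0,\infty)$ and all nonnegative $f\in C_c(D)$,
\[
\E\big[e^{-S^\gamma(f)}\,\big|\,X\big]=\exp\Big(-C(\gamma)\int f^{\gc/\gamma}\,d\mu\Big).
\]
\end{corollary}

We do not compute $\sigma$ explicitly, and we do not treat the boundary of $\cP_\eta$.

\section{Main frame of the proof}

In this section we prove the results from three propositions, which are established in Sections \ref{s:real}, \ref{s:tight} and \ref{s:nonzero}. Quoted results and elementary estimates are collected in Appendix \ref{s:tool}.

\subsection{Three propositions}

Let $\T=\R/2\pi\mathbb Z$. For real $\lambda>\gc$ define a positive measure on $D\times\T$ by
\[
\cM_t^\lambda(a)=e^{dt}\int a\big(x,\eta Y_t(x)\big)\,e^{\lambda(X_t(x)-m_t)}\,dx .
\]

\begin{proposition}\label{p:real}
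There is a finite nonzero measure $\bar\nu$ on pairs $(\phi,\theta)\in C(\R^d,\R)\times C(\R^d,\T)$, depending only on $d,\eta$ and on $k$ or $\rho$, with the following property. Given $X$, let $(x_i,h_i,\phi_i,\theta_i)$ be a Poisson process with intensity $\mu(dx)\otimes e^{-\gc h}dh\otimes\bar\nu$. Then, jointly for finitely many $\lambda>\gc$, the measures $\cM_t^\lambda$ converge stably for the vague topology to the locally finite measures
\[
\cM^\lambda(a)=\sum_ie^{\lambda h_i}\int_{\R^d}a(x_i,\theta_i(y))\,e^{\lambda\phi_i(y)}\,dy .
\]
If $\eta=0$ then $\theta\equiv0$. If $\eta\ne0$, then $\bar\nu$ is invariant under adding a constant to $\theta$.
\end{proposition}

\begin{proposition}\label{p:tight}
Let $\gamma_0\in\cP_\eta$ and let $B\subset D$ be compact. There are a neighborhood $O$ of $\gamma_0$, a constant $C$ and a tight family of nonnegative random variables $\Sigma_t$ such that
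\[
\E\big[|Z_t^\gamma(f)|^2e^{-\Sigma_t}\big]\le C\|f\|_\infty^2
\]
for all large $t$, all $\gamma\in O$ and all measurable $f$ supported in $B$.
\end{proposition}

In setting (M) we use a reference field. We fix once and for all a smooth radial kernel $k$ as in (S), and let $V=\lim_tV_t$. It is a field of type (M) on $\R^d$, whose function $L$ is constant on the diagonal. The phrase ``$X=V$'' refers either to setting (S) or to this example of (M).

\begin{proposition}\label{p:nonzero}
If $X=V$, $\gamma\in\cP_\eta$ and $0\not\equiv f\in C_c^\infty(\R^d)$, then $Z_t^\gamma(f)$ does not tend to $0$ in probability.
\end{proposition}

\subsection{Proof of Theorem \ref{t:main}}

\noindent{\it Tightness.} Let $\chi\in C_c^\infty(D)$ and $d/2<u'<u$. Apply Proposition \ref{p:tight} to $f=\chi e^{i\xi\cdot x}$, and integrate against $(1+|\xi|^2)^{-u'}d\xi$ and over $\gamma\in O$. This gives
\[
\E\Big[e^{-\Sigma_t}\int_O\|\chi Z_t^\gamma\|_{H^{-u'}}^2\,d\alpha\,d\beta\Big]\le C .
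\]
Since $\Sigma_t$ is tight, so is the integral. By Cauchy's formula, Rellich's theorem and the Arzel\`a--Ascoli theorem, $(Z_t)$ is tight in $\mathcal H$. Likewise, for each bounded compactly supported $f$, the functions $\gamma\mapsto Z_t^\gamma(f)$ are tight among holomorphic functions on $\cP_\eta$.

\medskip\noindent{\it Uniqueness.} Let $S$ be a stable subsequential limit. For real $\lambda>\gc$ we have $Z_t^\lambda(f)=\cM_t^\lambda(f(x)e^{i\theta})$. By Proposition \ref{p:real}, jointly with $X$ and in the sense of finite dimensional distributions in $(\lambda,f)$,
\begin{equation}\label{e:realsum}
S^\lambda(f)=\sum_if(x_i)\,e^{\lambda h_i}W_i(\lambda),\qquad W_i(\lambda)=\int e^{\lambda\phi_i(y)+i\theta_i(y)}dy .
\end{equation}
An element of $\mathcal H$ is determined by its values at rational $\lambda>\gc$. Hence \eqref{e:realsum} determines the law of $(X,S)$, and the whole family converges. The same argument applies to $Z_t^\gamma(f)$ when the discontinuity set of $f$ is a.s.\ $\mu$-null. Everything below also applies to such $f$.

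\medskip\noindent{\it The exponent.} For $\lambda>\gc$ let $\Xi(\lambda)=\sum_ie^{\lambda h_i}W_i(\lambda)$, the sum being over a Poisson process of intensity $e^{-\gc h}dh\otimes\bar\nu$. Multiplying this intensity by $m>0$ amounts to translating $h$. It therefore turns the process $\Xi(\lambda)$ into $m^{\lambda/\gc}\Xi(\lambda)$.

Choose a closed ball $B\subset D$ with $\mu(\partial B)=0$ a.s.; all but countably many small radii will do. Then $\gamma\mapsto\mu(B)^{-\gamma/\gc}S^\gamma(\1_B)$ is holomorphic on $\cP_\eta$ and has the marginals of $\Xi$ on $(\gc,\infty)$. So we may regard $\Xi$ as a random holomorphic function on $\cP_\eta$, whose law depends only on $\bar\nu$.

Fix $\gamma\in\cP_\eta$. There are finite linear combinations $\ell_n$ of evaluations at real points $\lambda>\gc$ such that $\ell_n(F)\to F(\gamma)$ for every holomorphic $F$ on $\cP_\eta$. Indeed, take a connected open set $O\Subset\cP_\eta$ containing $\gamma$ and an interval of $(\gc,\infty)$. By the identity theorem, evaluations on this interval span a dense subspace of the dual of the Hilbert space of square integrable holomorphic functions on $O$.

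The variable $\ell_n(\Xi)$ is an absolutely convergent Poisson sum; let $\Psi_n$ be its exponent. Since $\ell_n(\Xi)\to\Xi(\gamma)$, the limit is infinitely divisible, and its exponent $\Psi_\gamma$ is the locally uniform limit of $\Psi_n$ \cite[\S7]{Sato}. By \eqref{e:realsum} and Campbell's formula,
\[
\E\big[e^{i\Re\ell_n(S^\cdot(f))}\,\big|\,X\big]=\exp\Big(-\int\Psi_n(f(x))\,\mu(dx)\Big).
\]
Letting $n\to\infty$ gives \eqref{e:char}. Next, $\ell_n(m^{\cdot/\gc}\Xi)$ has exponent $m\Psi_n$ and converges to $m^{\gamma/\gc}\Xi(\gamma)$. This gives \eqref{e:scal}.

Finally, $\Psi_\gamma$ does not depend on $L$. If it vanished identically, $Z_t^\gamma(f)$ would tend to $0$ for $X=V$, contradicting Proposition \ref{p:nonzero}.\qed

\subsection{Proof of the corollaries}

If $\eta\neq0$, the invariance of $\bar\nu$ makes each $\Psi_n$ radial, hence also $\Psi_\gamma$. Together with \eqref{e:scal} and $\Psi_\gamma\not\equiv0$, this gives Corollary \ref{c:LRV}.

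For Corollary \ref{c:atom}, apply the uniqueness of the L\'evy--Khintchine representation to \eqref{e:scal}. The Gaussian part is a nonnegative quadratic form with $q(e^{\gamma a}z)=e^{\gc a}q(z)$. Taking traces and using $2\alpha\ne\gc$ shows that $q=0$. Use the coordinates $(h,w)\mapsto e^{\gamma h}w$ on $\C\setminus\{0\}$, with $h\in\R$ and $|w|=1$. In them, \eqref{e:scal} says that the L\'evy measure is $e^{-\gc h}dh\otimes\sigma$ with $\sigma$ finite. Thus, for some $\mathsf b\in\C$,
\[
\Psi_\gamma(z)=-i\Re(z\mathsf b)+\iint\Big(1-e^{i\Re(ze^{\gamma h}w)}+i\Re(ze^{\gamma h}w)\1_{\{h\le0\}}\Big)e^{-\gc h}dh\,\sigma(dw).
\]
If $\eta\ne0$, then $\sigma$ is uniform and $\mathsf b=0$. If $\eta=0$, then $\gamma\neq\gc$, and \eqref{e:scal} reads
\[
\mathsf b\,(e^{(\gamma-\gc)a}-1)=\int w\,d\sigma\int_0^ae^{(\gamma-\gc)h}dh,
\]
which gives the stated value of $\mathsf b$. In both cases $\sigma\ne0$, since $\Psi_\gamma\not\equiv0$. The bracket in \eqref{e:atom} is the sum of $\mathsf b\mu(f)$, of the terms with $h_i>0$, and of the compensated sum over $-A<h_i\le0$. Given $X$, the latter is a martingale in $A$, bounded in $L^2$ because $2\alpha>\gc$. Its limit yields \eqref{e:char}.

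Corollary \ref{c:real} follows from Proposition \ref{p:real} and Campbell's formula, with
\[
C(\gamma)=\gc^{-1}\,\Gamma(1-\gc/\gamma)\int\Big(\int e^{\gamma\phi(y)}dy\Big)^{\gc/\gamma}d\bar\nu .
\]
This constant is finite because $\cM^\gamma$ is locally finite.\qed

\section{Extreme values of star scale invariant fields}\label{s:ext}

In this section $V$ is as in (S). Let $\Lambda_t=d^{-1/2}e^{-t}\mathbb Z^d$. We write $[x]_t$ for the point of $\Lambda_t$ nearest to $x$, so that $|x-[x]_t|\le e^{-t}/2$. For $x\in\Lambda_t$ put
\[
h_x=V_t(x)-m_t,\qquad \psi_x(y)=V_t(x+e^{-t}y)-V_t(x).
\]
We call $x$ an \emph{$R$-peak} if $\psi_x(y)<0$ for all $y\in\Lambda_0$ with $0<|y|\le R$. Distinct $R$-peaks are more than $Re^{-t}$ apart. A \emph{test function} is a bounded continuous $\varphi(x,h,\psi)\ge0$ which vanishes when $|x|$ or $-h$ is large, and depends on $\psi$ only through its restriction to some ball.

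\begin{proposition}\label{p:ext}
{\rm(i)} There is a finite nonzero measure $\nu$ on $C(\R^d)$ such that, for every test function $\varphi$ and every bounded $\cF_\infty$-measurable $\Phi$,
\[
\E\Big[\Phi\exp\Big(-\sum_{t\text{-peaks }x}\varphi(x,h_x,\psi_x)\Big)\Big]\longrightarrow
\E\Big[\Phi\exp\Big(-\int(1-e^{-\varphi})\,M'(dx)\,e^{-\gc h}dh\,\nu(d\psi)\Big)\Big].
\]
{\rm(ii)} Fix a cube $B$ and $A_0>0$. With probability tending to one as $t\to\infty$ and then $R\to\infty$, every $x\in\Lambda_t\cap B$ with $h_x\ge-A_0$ is within $Re^{-t}$ of a $t$-peak $x'$ with $h_{x'}\ge h_x$.
\end{proposition}

We fix a closed cube $B$, on which constants may depend. Sums over $x$ run over $\Lambda_t\cap B$. To avoid boundary effects, the conclusions are drawn on compact subsets of the interior of $B$.

\subsection{A barrier and first moment bounds}

Put $g_t(s)=(s\wedge(t-s))^{1/8}$. For $A\ge1$ let
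\[
E_A(x)=\Big\{V_s(x)\le\tfrac stm_t+A+g_t(s)\text{ for all }s\le t\Big\},\qquad \mathcal B_A=\bigcap_xE_A(x).
\]
We will use the inequality $\frac st\ln t\le1+\ln_+s$, valid for $0\le s\le t$ and $t\ge1$. It shows that $\frac stm_t\ge m_n-C$ for $s\in[n-1,n]$ and $n\ge1$. The reflection argument at the first passage time gives
\[
\P(V_s(x)\ge a\text{ for some }x\in\Lambda_t\cap B,\ s\le n)\le2\,\P(\max_BV_n\ge a).
\]
Theorem \ref{t:aco} and a sum over integers $n\le t+1$ now yield
\begin{equation}\label{e:bar}
\P(\mathcal B_A^c)\le Ce^{-cA}.
\end{equation}

The density of $h_x$ at $h$ is at most $t\,e^{-dt-\gc h}$. Given $h_x=h$, the process $A+\frac stm_t-V_s(x)$ is a Brownian bridge from $A$ to $A-h$. By Lemma \ref{l:ballot}(i),
\begin{equation}\label{e:one}
\P(E_A(x),\,h_x\in dh)\le Ce^{-dt}(1+A)(1+A-h)\,e^{-\gc h}\1_{\{h\le A\}}\,dh .
\end{equation}

\begin{lemma}\label{l:first}
Let $\lambda>\gc$.

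{\rm(a)} There is $p\in(0,1)$ with the following property. Let $\xi$ be a piecewise continuous centered Gaussian field on a bounded set $U$, with $|\Cov(\xi(x),\xi(y))-t\wedge\ln\frac1{|x-y|}|\le C_0$. Then
\[
\E\Big[\Big(e^{dt}\int_Ue^{\lambda(\xi(x)-m_t)}dx\Big)^p\Big]\le C,
\]
where $C$ depends on $C_0$, $\lambda$ and a cube containing $U$, but not on $t\ge1$.

{\rm(b)} Let $\xi_t=V_t$ or $\xi_t=\rho_t*V$. For every $\delta>0$,
\[
\lim_{A_0\to\infty}\limsup_{t\to\infty}\P\Big(e^{dt}\int_B\1_{\{h_{[x]_t}<-A_0\}}e^{\lambda(\xi_t(x)-m_t)}dx>\delta\Big)=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{e:bar} and \eqref{e:one},
\[
\P\Big(\sum_xe^{\lambda h_x}>v\Big)\le Ce^{-cA}+Ce^{C_1A}/v,
\]
where the exponents $c$ and $C_1$ can be taken independent of $B$, by covering it with unit cubes. Taking $A$ to be a small multiple of $\ln v$ gives a polynomial tail, and hence (a) for $\xi(x)=V_t([x]_t)$. The general case follows from Kahane's inequality \cite{Kah} for the concave function $v\mapsto v^p$, after adding to $\xi$ an independent Gaussian constant of bounded variance.

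For (b), let $\bar x=[x]_t$ and $N=\xi_t(x)-V_t(\bar x)$. By Lemma \ref{l:cov}, $\Var N$ and $\sup_{s\le t}|\Cov(N,V_s(\bar x))|$ are bounded. The Cameron--Martin formula gives
\[
\E\big[e^{\lambda N}e^{\lambda h_{\bar x}};E_A(\bar x),\,h_{\bar x}<-A_0\big]\le C\,\E\big[e^{\lambda h_{\bar x}};E_{A+C}(\bar x),\,h_{\bar x}<C-A_0\big].
\]
By \eqref{e:one}, $e^{dt}$ times the right side tends to $0$ as $A_0\to\infty$, uniformly in $t$. We conclude with \eqref{e:bar}.
\end{proof}

\subsection{Clustering}

Let $J\ge1$. We write $\epsilon_A(J)$ for any quantity, independent of large $t$, which tends to $0$ as $J\to\infty$ for fixed $A$. Call $x$ \emph{high} if $|h_x|\le A$. The process $b_s(x)=\frac stV_t(x)-V_s(x)$ is a Brownian bridge from $0$ to $0$, independent of $h_x$. Define
\begin{align*}
\cG(x)&=\{x\text{ is high},\ b_s(x)\ge-2A-g_t(s)\text{ for all }s\le t\},\\
\cG_J(x)&=\cG(x)\cap\{b_s(x)\ge g_t(s)\text{ for all }s\in[J,t-J]\}.
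\end{align*}
On $E_A(x)$, a high point satisfies $\cG(x)$. By Lemma \ref{l:ballot} and the bound on the density of $h_x$,
\begin{equation}\label{e:G}
\sum_x\P(\cG(x))\le C_A,\qquad\sum_x\P(\cG(x)\setminus\cG_J(x))\le\epsilon_A(J).
\end{equation}

\begin{lemma}\label{l:pair}
The sum of $\P(\cG_J(x)\cap\cG_J(y))$ over pairs with $e^{J-t}\le|x-y|\le e^{-J}$ is at most $\epsilon_A(J)$.
\end{lemma}

\begin{proof}
Write $|x-y|=e^{-u}$, $T=t-u$, $v=m_t/t$ and $w_s=vs-V_s(y)=b_s(y)-\frac sth_y$. For large $t$ we have $\gc/2\le v\le\gc$. On $\cG_J(y)$,
\[
w_u\ge g_t(u)-A,\qquad|w_t|\le A,\qquad w_s\ge-3A-g_t(u)-g_T(s-u)\quad(u\le s\le t),
\]
where we used $g_t(s)\le g_t(u)+g_T(s-u)$. The increments of $w$ after time $u$ are independent of $\cF_u$ and of the path $V_\cdot(x)$.

We have $v^2T/2\ge dT-\frac32\frac Tt\ln t\ge dT-\frac32\ln T-\frac32$. So, given $w_u\ge-A$, the density of $w_t$ on $[-A,A]$ is at most $C_ATe^{-dT}e^{-\gc w_u/2}$. Given also $w_t$, and if $w_u\ge g_t(u)-A$, Lemma \ref{l:ballot}(i) bounds the probability of the third condition by $C_A(1+|w_u|)^2/T$. Hence
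\[
\P(\cG_J(x)\cap\cG_J(y))\le C_A\,\P(\cG(x))\,e^{-d(t-u)}e^{-\gc g_t(u)/4}.
\]
For each $x$ there are at most $Ce^{d(t-n)}$ points $y$ with $u\in[n,n+1]$. Sum over $n$ and use \eqref{e:G}.
\end{proof}

Thus, outside an event of probability $Ce^{-cA}+\epsilon_A(J)$, the following holds.
\begin{itemize}
\item[$(\ast)$] No point has $h_x>A$. Every high point satisfies $\cG_J(x)$. Any two high points are at distance less than $e^{J-t}$ or more than $e^{-J}$.
\end{itemize}
Assume $(\ast)$ and let $t$ be large. If $x$ is high, the highest lattice point within $e^{-J}/2$ of $x$ is a $t$-peak, and it lies within $e^{J-t}$ of $x$. This proves Proposition \ref{p:ext}(ii). Moreover, a high point is a $t$-peak if and only if it is an $e^J$-peak.

\subsection{One point asymptotics}

Fix a test function $\varphi$ which vanishes for $h<-A$ and for $x$ outside a compact subset of the interior of $B$. Fix $r\ge J+1$. Let $H(x)$ be the event that $\cG_J(x)$ holds and $x$ is an $e^J$-peak. Let $\tilde H(x)\supset H(x)$ be the event that $x$ is a high $e^J$-peak and
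\begin{equation}\label{e:flat}
b_s(x)\ge0\text{ on }[r,t-J],\qquad b_s(x)\ge-2A-(t-s)^{1/8}\text{ on }[t-J,t].
\end{equation}
Put
\[
I_x=\1_{H(x)}\big(1-e^{-\varphi(x,h_x,\psi_x)}\big),\qquad p_x=\E[I_x\,|\,\cF_r],
\]
and define $\tilde p_x\ge p_x$ in the same way from $\tilde H(x)$.

\begin{lemma}\label{l:asym}
There is a finite measure $\nu_{A,J}$ on $C(\R^d)$, not depending on $r$, $B$ or $\varphi$, such that almost surely, uniformly in $x$ as $t\to\infty$,
\[
d^{d/2}e^{dt}\,\tilde p_x=z_+e^{dr-\gc z}\int_{-A}^A\!\int\big(1-e^{-\varphi(x,h,\psi)}\big)\,\nu_{A,J}(d\psi)\,e^{-\gc h}dh+o(1),\qquad z=\gc r-V_r(x).
\]
\end{lemma}

\begin{proof}
We condition on $\cF_r$, and it is enough to follow a convergent sequence of points $x$. Let $T=t-r$. Uniformly in $|h|\le A$, the conditional density of $h_x$ is
\[
(1+o(1))\,\frac t{\sqrt{2\pi}}\,e^{-dt}e^{dr-\gc(z+h)} .
\]
Condition further on $h_x=h$. Then $\hat b_u=b_{t-u}(x)$, $u\le T$, is a Brownian bridge from $0$ to $b_r=z+o(1)$. Let $\mathcal A$ be the event \eqref{e:flat}, and let $\mathcal A_n$ be its constraints on $\hat b|_{[0,n]}$, for $n\ge J$.

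Write $\mathsf p_T$ for the heat kernel. Under the measure $t\1_{\mathcal A}\P$, the density of $\hat b|_{[0,n]}$ with respect to Wiener measure is
\[
\1_{\mathcal A_n}\frac{\mathsf p_{T-n}(b_r-\hat b_n)}{\mathsf p_T(b_r)}\;t\Big(1-e^{-2\hat b_n(b_r)_+/(T-n)}\Big)=2z_+\hat b_n\1_{\mathcal A_n}+o(1).
\]
The left side is at most $C\hat b_n\1_{\mathcal A_n}$, so the error is small in $L^1$. The densities $\hat b_n\1_{\mathcal A_n}$ form a martingale and define a finite measure $Q$ on paths.

We turn to the shape. Projecting the increments of the field on those of $V_\cdot(x)$, as in \cite{DRSV1}, gives $\psi_x=\psi^{(T)}+o(1)$ locally uniformly, where
\[
\psi^{(n)}(y)=\Upsilon_n(y)-\int_0^n\big(1-k(e^{-u}y)\big)\big(\gc\,du+d\hat b_u\big).
\]
Here $\Upsilon$ is centered Gaussian, independent of $\cF_r$ and of $V_\cdot(x)$. It has independent increments in $n$, and $\Upsilon_n$ has covariance
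\[
\int_0^n\big[k(e^{-u}(y-y'))-k(e^{-u}y)k(e^{-u}y')\big]du .
\]
The $o(1)$ is deterministic under our conditioning. It comes from the continuity of $V_r$ and from $V_t(x)/t\to\gc$. We let $Q$ also carry an independent copy of $\Upsilon$. For fixed $n$, the law of $\psi^{(n)}$ under $t\1_{\mathcal A}\P$ is then within $o(1)$, in total variation, of $2z_+$ times its law under $Q$.

Let $n<n'\le T$ and $\Delta=\psi^{(n')}-\psi^{(n)}$. For $y\ne y'$ in a fixed ball, put
\[
N=\frac{\Delta(y)-\Delta(y')}{(e^{-n}|y-y'|)^{1/2}} .
\]
Positive definiteness gives $|k(y)-k(y')|^2\le2(1-k(y-y'))\le C|y-y'|$. So $N$ is Gaussian with bounded mean and variance, and $\sup_u|\Cov(N,\hat b_u)|\le C$. By the Cameron--Martin formula,
\[
\E[e^{\pm N};\mathcal A]\le C\,\P(\min\hat b\ge-C)\le C/t,
\]
with constants that do not depend on $n,n',t$. Since $\Delta(0)=0$, Kolmogorov's criterion gives $t\,\E[\sup|\Delta|;\mathcal A]\le Ce^{-n/2}$, the supremum being over the ball.

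Letting $t\to\infty$ in this bound with $z>0$ shows that $\psi^{(n)}$ converges locally uniformly, in $Q$-measure, to some $\psi$. Taking $n'=T$ then shows that the law of $\psi_x$ under $t\1_{\mathcal A}\P$ is asymptotic, in the weak sense, to $2z_+$ times the law of $\psi$ under $Q$.

For $y\ne0$ we have $k(y)<1$, as otherwise $k$ would be periodic. Hence $\Upsilon_1(y)$ is nondegenerate, and $Q(\psi(y)=0)=0$. The condition of being an $e^J$-peak therefore passes to the limit. We take for $\nu_{A,J}$ the law of $\psi$ under $Q$, restricted to this condition and multiplied by $d^{d/2}\sqrt{2/\pi}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:ext}(i)}

Given $\cF_r$, and for large $t$, the variable $I_x$ is independent of the family $(I_y)_{|y-x|>2e^{-r}}$. Apply the Chen--Stein bound (Theorem \ref{t:agg}) to Bernoulli variables with success probabilities $I_x$:
\begin{equation}\label{e:cs}
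\Big|\E\Big[\prod_x(1-I_x)\,\Big|\,\cF_r\Big]-e^{-\sum_xp_x}\Big|\le\sum_{|x-y|\le2e^{-r}}p_xp_y+\sum_{0<|x-y|\le2e^{-r}}\E[I_xI_y\,|\,\cF_r].
\end{equation}
The last sum has mean at most $\epsilon_A(J)$, by Lemma \ref{l:pair} and the separation of peaks. By Lemma \ref{l:asym}, the first sum is at most
\[
\big(C_{A,J}\sup_Bz_+e^{-\gc z}+o(1)\big)\sum_xp_x .
\]
Here $\E\sum_xp_x\le C_A$ by \eqref{e:G}, and $\inf_Bz\to\infty$ in probability as $r\to\infty$, by Theorem \ref{t:aco}. So the first sum tends to $0$ in probability as $t\to\infty$ and then $r\to\infty$.

Let $\mathcal B_A^r\in\cF_r$ be the event that the inequalities defining $\mathcal B_A$ hold for $s\le r$. On this event, $\tilde H(x)\setminus H(x)\subset\cG(x)\setminus\cG_J(x)$. Hence
\[
\E\Big[\sum_x(\tilde p_x-p_x);\mathcal B_A^r\Big]\le\epsilon_A(J).
\]
The limit of $\sum_x\tilde p_x$ as $t\to\infty$ is given by Lemma \ref{l:asym}. As $r\to\infty$, the measure $z_+e^{dr-\gc z}dx$ converges to $M'$ on $B$ in probability, by Theorem \ref{t:crit}.

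Write $\mathcal N_t(\varphi)$ for the sum over $t$-peaks in the proposition. On $(\ast)$ we have $e^{-\mathcal N_t(\varphi)}=\prod_x(1-I_x)$. Let $|\Phi|\le1$ be measurable with respect to some $\cF_{r_0}$; by density it is enough to treat such $\Phi$. Letting $t\to\infty$ and then $r\to\infty$, we obtain
\begin{multline}\label{e:approx}
\limsup_{t\to\infty}\Big|\E\big[\Phi e^{-\mathcal N_t(\varphi)}\big]-\E\Big[\Phi\exp\Big(-\int_{|h|\le A}(1-e^{-\varphi})\,M'(dx)\,e^{-\gc h}dh\,\nu_{A,J}(d\psi)\Big)\Big]\Big|\\
\le Ce^{-cA}+\epsilon_A(J).
\end{multline}
Choose $J=J_A\to\infty$ so fast that the right side tends to $0$ as $A\to\infty$ through the integers, for every cube. Put $\nu_A=\nu_{A,J_A}$. Then the first expectation in \eqref{e:approx} converges as $t\to\infty$, the second converges as $A\to\infty$, and the limits agree.

Take $\Phi=1$ and $1-e^{-\varphi}=\frac12\chi(x,h)F(\psi)$. Here $\chi\not\equiv0$ is continuous with compact support, $F$ is continuous in the restriction of $\psi$ to a ball, and both take values in $[0,1]$. Then $\E[e^{-\xi\nu_A(F)}]$ converges, where $\xi\in(0,\infty)$ a.s.\ does not depend on $A$. So $\nu_A(F)$ converges in $[0,\infty]$. The limit is finite, because $\mathcal N_t(\varphi)$ is tight by Lemma \ref{l:first}(a).

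Finite measures on a Polish space are weakly sequentially complete \cite[\S8.7]{Bog}. Hence $\nu_A$ converges weakly after restriction to any ball. The limits are consistent and define a finite measure $\nu$ on $C(\R^d)$. We may now pass to the limit in \eqref{e:approx}.

Finally, Theorem \ref{t:aco} applies to the multilinear interpolation of $V_t|_{\Lambda_t}$. So $\max_xh_x$ is tight, and (ii) shows that $\nu\neq0$.\qed

\section{Proof of Proposition \ref{p:real} and Lemma \ref{l:crit}}\label{s:real}

Fix $\lambda_1,\dots,\lambda_n>\gc$ and nonnegative $a_j\in C_c(D\times\T)$, and put $\cZ_t=\sum_j\cM_t^{\lambda_j}(a_j)$. By Campbell's formula, we must show that
\begin{equation}\label{e:lap}
\E[\Phi e^{-\cZ_t}]\to\E[\Phi e^{-\mu(F)}]
\end{equation}
for bounded $\sigma(X)$-measurable $\Phi$, and that $F$ is finite, where
\[
F(x)=\iint\Big(1-\exp\Big(-\sum_je^{\lambda_jh}\int a_j(x,\theta(y))e^{\lambda_j\phi(y)}dy\Big)\Big)e^{-\gc h}dh\,d\bar\nu .
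\]
In this section $Y$ may be any field of the same type as $X$ and independent of it.

\subsection{The case $X=V$}

For $x\in\Lambda_t$ write
\[
X_t(x+e^{-t}y)-m_t=h_x+\phi_x(y),\qquad\theta_x(y)=\eta Y_t(x+e^{-t}y)\in\T .
\]
In (S), $\phi_x=\psi_x$. In (M),
\begin{equation}\label{e:Theta}
\phi_x=\rho*\psi_x+\Theta(e^tx+\cdot),\qquad\Theta(y)=\big(\rho_t*(V-V_t)\big)(e^{-t}y).
\end{equation}
The field $\Theta$ is independent of $\cF_t$ and has the law of $\rho*V$. It is stationary with finite range of dependence.

Let $x^1_t,\dots,x_t^l$ converge to distinct points. The fields $Y_t(x^i_t+e^{-t}\cdot)-Y_t(x_t^i)$ converge in law, locally uniformly, to independent copies of a Gaussian field whose law does not involve $L$. Indeed, they are tight by Kolmogorov's criterion and their covariances converge; the contribution of $L$ vanishes by continuity. Moreover, any nontrivial linear combination of the $Y_t(x_t^i)$ has diverging variance, also after adding a fixed combination of these increments. So for $\eta\neq0$ the phases $\eta Y_t(x_t^i)$ are asymptotically uniform, independent, and independent of the increments.

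The limiting points in Proposition \ref{p:ext} have distinct locations, since $M'$ has no atoms. Hence the process of $(x,h_x,\phi_x,\theta_x)$ over $t$-peaks converges stably to a Poisson process with intensity $M'\otimes e^{-\gc h}dh\otimes\bar\nu$, with $\bar\nu$ as announced. In (M), $\mu$ is a constant multiple of $M'$ by Theorem \ref{t:crit}, and we absorb the constant in $\bar\nu$.

Let $\cZ_t^{A_0,R}$ be the part of $\cZ_t$ coming from the balls of radius $Re^{-t}$ around the $t$-peaks with $h_x\ge-A_0$. These balls are disjoint for $t>2R$. So $\cZ_t^{A_0,R}$ converges stably to the corresponding Poisson sum. By Proposition \ref{p:ext}(ii) and Lemma \ref{l:first}(b), $\cZ_t-\cZ_t^{A_0,R}$ tends to $0$ in probability as $t\to\infty$, then $R\to\infty$, then $A_0\to\infty$. The Poisson sums increase to $\sum_j\cM^{\lambda_j}(a_j)$, which is finite by Lemma \ref{l:first}(a). This proves \eqref{e:lap} and completes the proof in setting (S).

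Taking the $a_j$ constant on a ball shows that the integral defining $F$ is finite for constant $a_j$. By dominated convergence, $F\in C_c(D)$ in general.

\subsection{General covariances}

Since $\Var(\rho^0_t*X(x))=t+j_0+L(x,x)+o(1)$ for a constant $j_0=j_0(\rho^0)$, Lemma \ref{l:crit} amounts to the convergence of
\[
\mu_t(dx)=\sqrt{\pi t/2}\,\exp\big(\gc\,\rho_t^0*X(x)-d(t+j_0)\big)\,dx
\]
to $\mu$. This expression does not involve $L$.

Suppose first that $X=V+G$, where $G$ is continuous and is a function of $V$ and of an auxiliary field independent of $(V,Y)$. Compared with the case $X=V$, the measure $\cM_t^\lambda$ is multiplied by $e^{\lambda\rho_t*G}$, which tends to $e^{\lambda G}$ locally uniformly. By stable convergence, the limit is obtained by adding $G(x_i)$ to $h_i$. This multiplies the intensity by $e^{\gc G}$, and the limit of $\mu_t$ is multiplied by the same factor. So both statements hold for such $X$.

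Now let $X$ be arbitrary, and let $U\Subset D$ be open and contain the supports under consideration. Let $\vartheta_n$ be an even nonnegative smooth mollifier at scale $1/n$, and let $T_n$ be the Fourier multiplier $(1-\hat\vartheta_n^2)^{1/2}$. With $X'$ a copy of $X$ independent of $(V,Y)$, put
\[
X^{(n)}=\vartheta_n*X'+T_nV\quad\text{on }U .
\]
Let $K_V$ be the covariance of $V$. The spectral density of $V-T_nV$ is at most $\hat\vartheta_n^4\hat K_V$, which decreases rapidly. So $X^{(n)}$ is of the form $V+G$ just treated. Its covariance is
\[
K_V+\vartheta_n^{\otimes2}*(K-K_V).
\]
As $K-K_V$ is continuous, this differs from $K$ on $U\times U$ by at most some $\delta_n\to0$.

Consider functionals of the form
\[
\mathcal E(X)=e^{iX(f_0)-\cZ(X)},\qquad\cZ(X)=\int e^{\lambda_\iota X(\rho_\iota)}\pi(d\iota).
\]
Here $\pi$ is a finite positive measure, all test functions are supported in $U$, and $\lambda_\iota,\|\rho_\iota\|_1,\|f_0\|_1\le C_0$. Interpolate along $\sqrt s\,X+\sqrt{1-s}\,X^{(n)}$, with the two fields independent. Gaussian integration by parts bounds the derivative of $\E[\mathcal E]$ by $C\delta_n\E[(1+\cZ+\cZ^2)e^{-\cZ}]$. Hence
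\begin{equation}\label{e:interp}
\big|\E[\mathcal E(X)]-\E[\mathcal E(X^{(n)})]\big|\le C\delta_n,
\end{equation}
where $C$ depends only on $C_0$, and in particular not on $\pi$.

Let $0\le f\in C_c(U)$ with $f\not\equiv0$. Expanding the square and applying \eqref{e:interp} to each term, we see that $\E[(e^{-\mu_t(f)}-e^{-\mu_{t'}(f)})^2]$ is within $C\delta_n$ of the same quantity for $X^{(n)}$. Thus $e^{-\mu_t(f)}$ is Cauchy in $L^2$. Using two different mollifiers $\rho^0$ for $t$ and $t'$ shows that the limit does not depend on $\rho^0$. Applying \eqref{e:interp} to $e^{-a\mu_t(f)}$, with $a\to0$ and $a\to\infty$, shows that $\lim_t\mu_t(f)\in(0,\infty)$ a.s. This proves Lemma \ref{l:crit}.

Finally, apply \eqref{e:interp} to $e^{iX(f_0)-\cZ_t}$, conditionally on $Y$, and to $e^{iX(f_0)-\mu_t(F)}$. For $X^{(n)}$ the two expectations have the same limit. Letting $n\to\infty$ gives \eqref{e:lap} for $\Phi=e^{iX(f_0)}$. These variables span a dense subspace of $L^1(\sigma(X))$, so \eqref{e:lap} follows.\qed

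\section{Proof of Proposition \ref{p:tight}}\label{s:tight}

Suppose first that $\Re\gamma_0>\gc$. Choose $\gc<\lambda_1<\Re\gamma_0<\lambda_2$ and put $\Sigma_t=\sum_j\cM_t^{\lambda_j}(\1_B)$. This is tight by Lemma \ref{l:first}(a). For $\gamma$ near $\gamma_0$ we have $|Z^\gamma_t(f)|\le\|f\|_\infty\Sigma_t$, and the claim follows.

Otherwise, the definition of $\cP_\eta$ provides a bounded neighborhood $O$ of $\gamma_0$ and constants $\lambda>\gc$ and $\delta,\kappa>0$ such that, on $O$,
\begin{equation}\label{e:param}
2\alpha\ge\lambda,\qquad\beta^2+\eta^2-(\gc-\alpha)^2\ge6\delta,\qquad\kappa\alpha/\lambda\le\delta .
\end{equation}
All constants below are uniform in $\gamma\in O$.

\subsection{The damping factor and its expansion}

Let $B'\subset D$ be a compact neighborhood of $B$ and let $t_0$ be a large constant. The \emph{scales} are the numbers $t,t-1,t-2,\dots$ which are at least $t_0$. A \emph{site} is a pair $(j,z)$ where $j$ is a scale and $z\in\Lambda_j\cap B'$. For a set $I$ of sites put
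\[
\Sigma(I)=\sum_{(j,z)\in I}a_{j,z},\qquad a_{j,z}=e^{-\kappa(t-j)}\,e^{\lambda(X_j(z)-m_j)} .
\]
Let $\Sigma_t$ be the sum over all sites. By Lemma \ref{l:first}(a), $\E[\Sigma_t^p]\le C\sum_je^{-p\kappa(t-j)}\le C$. So $\Sigma_t$ is tight.

Let $\zeta$ be the density of $Z_t^\gamma$. It suffices to prove that
\begin{equation}\label{e:goal}
\iint_{B\times B}\big|\E\big[\zeta(x)\overline{\zeta(y)}\,e^{-\Sigma_t}\big]\big|\,dx\,dy\le C .
\end{equation}
For a scale $r$ let
\[
I_r(x)=\{(j,z):\ j>r,\ |z-x|\le e^{-r}\}.
\]
These sets decrease in $r$ and are empty for $r\ge t$. Fix $x,y\in B$. Let $u$ be the smallest scale with $|x-y|>2e^{-u}$, and let $u=t$ if there is none. Then $I_u(x)$ and $I_u(y)$ are disjoint, $|x-y|\le Ce^{-u}$, and $t\wedge\ln\frac1{|x-y|}=u+O(1)$.

We use the telescoping identity
\[
e^{-\Sigma(I_u(x))}=1+\sum_{u\le r<t}e^{-\Sigma(I_u(x)\setminus I_r(x))}\Big(e^{-\Sigma(I_r(x)\setminus I_{r+1}(x))}-1\Big),
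\]
and the same identity at $y$. They express $e^{-\Sigma_t}$ as a sum of terms
\[
F=e^{-\Sigma(\mathcal O)}\,\tau\,\tau',\qquad\mathcal O=\text{the set of sites outside }I_r(x)\cup I_{r'}(y).
\]
In each term, the point $x$ is of one of two kinds:
\begin{itemize}
\item \emph{free}, in which case $r=u$ and $\tau=1$;
\item \emph{marked}, in which case $u\le r<t$ and $\tau=e^{-\Sigma(I_r(x)\setminus I_{r+1}(x))}-1$.
\end{itemize}
The same alternative holds for $y$, with $r'$ and $\tau'$. The term $F$ involves no site of $I_{r+1}(x)\cup I_{r'+1}(y)$. So every site $(j,z)$ that it involves satisfies
\begin{equation}\label{e:outer}
j\wedge\ln\tfrac1{|x-z|}\le r+1,\qquad j\wedge\ln\tfrac1{|y-z|}\le r'+1 .
\end{equation}

\subsection{A complex shift}

Fix a term $F$ and let $\bar x=[x]_r$, $\bar y=[y]_{r'}$. For a large constant $n_0$, put $s=(r+n_0)\wedge t$, $s'=(r'+n_0)\wedge t$ and
\[
N=X_t(x)-X_r(\bar x)+X_t(y)-X_{r'}(\bar y),\qquad N'=X_t(x)-X_s(x)-X_t(y)+X_{s'}(y).
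\]
Then $\gamma X_t(x)+\bar\gamma X_t(y)=\alpha N+i\beta N'+R$, where
\[
R=\alpha X_r(\bar x)+\alpha X_{r'}(\bar y)+i\beta\big(X_s(x)-X_{s'}(y)\big).
\]
By Lemma \ref{l:cov}(ii) and \eqref{e:outer}, we can fix $n_0$ so that, for every site involved in $F$,
\begin{equation}\label{e:small}
\lambda(|\beta|+1)\,|\Cov(N',X_j(z))|\le\pi/3 .
\end{equation}
This is the only place in this section where the continuity of $L$ is used. Since $r,r'\ge u$, Lemma \ref{l:cov}(i) shows that $N$ and $N'$ both have variance $2t-r-r'+O(1)$. It also shows that both have bounded covariance with each value of the field appearing in $R$ or $F$.

Let $\mathbf X$ be the finite vector of these values, and write $e^RF=G(\mathbf X)$, an entire function. For real $w$, the Cameron--Martin formula gives
\[
\E\big[e^{\alpha N+wN'}G(\mathbf X)\big]=\E\big[e^{\alpha N+wN'}\big]\;\E\Big[G\big(\mathbf X+\alpha\Cov(\mathbf X,N)+w\Cov(\mathbf X,N')\big)\Big].
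\]
For $|\Im w|<|\beta|+1$, \eqref{e:small} shows that each shifted $a_{j,z}$ has argument in $[-\pi/3,\pi/3]$. The shifted $F$ is then bounded by $4$. So both sides are holomorphic in this strip, and we may take $w=i\beta$.

After this shift, $a_{j,z}$ becomes a number with real part at least $2c\,a_{j,z}$ and modulus at most $Ca_{j,z}$, for some $c>0$. Also, $R$ changes by $O(1)$. Put $\bar\tau=1$ if $x$ is free and $\bar\tau=1-e^{-c\Sigma(I_r(x))}$ if $x$ is marked, and define $\bar\tau'$ likewise. We get
\[
\big|\E\big[e^{\gamma X_t(x)+\bar\gamma X_t(y)}F\big]\big|\le Ce^{\frac{\alpha^2-\beta^2}2(2t-r-r')}\,\E\Big[e^{\alpha X_r(\bar x)+\alpha X_{r'}(\bar y)}e^{-2c\Sigma(\mathcal O)}\,\bar\tau\bar\tau'\Big].
\]
The independent field $Y$ contributes the factor
\[
\E\big[e^{i\eta(Y_t(x)-Y_t(y))}\big]\le Ce^{-\eta^2(t-u)}\le Ce^{-\frac{\eta^2}2(2t-r-r')} .
\]
Now $d-\alpha\gc+\alpha^2/2=(\gc-\alpha)^2/2$ and $t/r\le1+t-r$. So \eqref{e:param} gives
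\[
e^{dt-\alpha m_t}\,e^{\frac{\alpha^2-\beta^2-\eta^2}2(t-r)}\,e^{\alpha X_r(\bar x)}\le Ce^{dr}e^{-2\delta(t-r)}e^{\alpha(X_r(\bar x)-m_r)}\le Ce^{dr}e^{-\delta(t-r)}a_{r,\bar x}^{\alpha/\lambda}.
\]
The same holds at $y$. Altogether,
\begin{equation}\label{e:term}
\big|\E\big[\zeta(x)\overline{\zeta(y)}F\big]\big|\le Ce^{-\delta(2t-r-r')}\;\E\Big[e^{d(r+r')}\,(a_{r,\bar x}\,a_{r',\bar y})^{\alpha/\lambda}\,e^{-2c\Sigma(\mathcal O)}\,\bar\tau\bar\tau'\Big].
\end{equation}

\subsection{Summation}

Fix $r$, $r'$ and the kinds of the two points. Integrate the quantity inside the last expectation over the pairs $(x,y)$ for which this term occurs. We claim that the result is bounded by a constant, whatever the values of the $a_{j,z}\ge0$. Summing \eqref{e:term} over $r$ and $r'$ then proves \eqref{e:goal}.

\medskip\noindent{\it Both points are free.} Here $r=r'=u$ and $|x-y|\le Ce^{-r}$, and $\mathcal O$ contains all sites of scale $r$. Let $\Sigma'=\sum_za_{r,z}$. Since $2\alpha/\lambda\ge1$, the integral is at most
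\[
Ce^{-2c\Sigma'}\sum_za_{r,z}^{2\alpha/\lambda}\le Ce^{-2c\Sigma'}(\Sigma')^{2\alpha/\lambda}\le C .
\]

\medskip\noindent{\it At least one point is marked.} Here $u<t$, so $|x-y|>2e^{-u}$. Hence the sites $(r,\bar x)$ and $(r',\bar y)$ belong to $\mathcal O$, and
\[
(a_{r,\bar x}\,a_{r',\bar y})^{\alpha/\lambda}e^{-c\Sigma(\mathcal O)}\le C .
\]
Let $\mathcal K$ be a random set which contains each site independently with probability $1-e^{-ca_{j,z}}$. The remaining factor $e^{-c\Sigma(\mathcal O)}\bar\tau\bar\tau'$ is the probability of the following event: $\mathcal K\subset I_r(x)\cup I_{r'}(y)$, and $\mathcal K$ meets the set $I_r(x)$ or $I_{r'}(y)$ of each marked point.

By Fubini's theorem, it is enough to show that for a fixed nonempty $\mathcal K$, the pairs $(x,y)$ realizing this event have measure at most $Ce^{-d(r+r')}$. Order the sites once and for all, and let $z_0$ be the position of the first site of $\mathcal K$.

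Suppose that $x$ is free and $y$ is marked. Then $r=u\le r'$ and $|x-y|\le Ce^{-r}$, so $|x-z_0|\le Ce^{-r}$. The set $\mathcal K\setminus I_r(x)$ depends only on $x$, is nonempty, and is contained in $I_{r'}(y)$. So, given $x$, the point $y$ lies within $e^{-r'}$ of its first site. This gives the bound. The opposite case is symmetric.

Suppose that both points are marked. Then $|x-z_0|\le e^{-r}$ or $|y-z_0|\le e^{-r'}$. In the first case we locate $y$ from $x$ as before, and in the second we exchange their roles. This proves the claim and the proposition.\qed

\section{Proof of Proposition \ref{p:nonzero}}\label{s:nonzero}

In (M), with $\Theta$ as in \eqref{e:Theta}, we have
\[
Z_t^\gamma(f)=\int\zeta_t(y)\,e^{\gamma\Theta(y)}dy,\qquad
\zeta_t(y)=\Big(f\,e^{\gamma(\rho_t*V_t-m_t)+i\eta Y_t}\Big)(e^{-t}y).
\]
In (S), the variable $Z_{t+1}^\gamma(f)$ has the same form, up to a deterministic factor with a nonzero limit. There we take $\Theta=(V_{t+1}-V_t)(e^{-t}\cdot)$, $\rho=\delta_0$, and $Y_{t+1}$ in place of $Y_t$.

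In both cases $\Theta$ is stationary and independent of $\zeta_t$. Its covariance $C_\Theta$ is continuous, compactly supported, nonzero and independent of $t$. Moreover $\|\zeta_t\|_2$ is tight, by Lemma \ref{l:first}(a) with $\lambda=2\alpha$.

Call the integral $Z$. Its conditional variance given $\zeta_t$ is
\[
v_t=\iint\zeta_t(y)\overline{\zeta_t(y')}\,q(y-y')\,dy\,dy',\qquad q=\big|\E e^{\gamma\Theta(0)}\big|^2\big(e^{|\gamma|^2C_\Theta}-1\big).
\]
All powers of $C_\Theta$ are positive definite, so $\hat q\ge c\,\hat C_\Theta$. The function $\hat C_\Theta$ is nonnegative, analytic and nonzero. Hence $\hat q>0$ almost everywhere.

Suppose that $Z\to0$ in probability. Let $Z'$ be obtained by resampling $\Theta$; then $Z-Z'\to0$ as well. Split the integral into unit cubes, and group these into finitely many families of independent cubes. This gives $\E[|Z-Z'|^4\,|\,\zeta_t]\le C\|\zeta_t\|_2^4$. By the Paley--Zygmund inequality,
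\[
\P\big(|Z-Z'|^2\ge v_t\,\big|\,\zeta_t\big)\ge c\,v_t^2/\|\zeta_t\|_2^4 .
\]
Therefore $v_t\to0$ in probability. For $g\in C_c(\R^d)$ and $\epsilon>0$, Plancherel's formula gives
\[
\sup_{y_0}\Big|\int\zeta_t(y_0+y)g(y)\,dy\Big|\le C\|\zeta_t\|_2\,\big\|\hat g\1_{\{\hat q<\epsilon\}}\big\|_2+C\|g\|_2\sqrt{v_t/\epsilon}.
\]
So the left side tends to $0$ in probability, for every $g$.

On the other hand, by Proposition \ref{p:ext} and the argument of Section \ref{s:real}, the functions $\zeta_t(e^tx+\cdot)$ at the $t$-peaks converge in law, locally uniformly, to functions of the form
\[
f(x_i)\exp\big(\gamma(h_i+\rho*\psi_i)+i\theta_i\big).
\]
Since $\nu\ne0$ and $M'$ has full support, there are points with $f(x_i)\neq0$, and the corresponding functions do not vanish. For some $g$ in a countable dense family, one of them has nonzero integral against $g$ with positive probability. This is a contradiction.\qed

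\appendix
\section{Toolbox}\label{s:tool}

We first state the three quoted theorems.

\begin{theorem}[{\cite[Theorem 1.1]{Aco}}]\label{t:aco}
Let $\xi_t$ be continuous centered Gaussian fields on a cube $B$. Suppose that $|\Cov(\xi_t(x),\xi_t(y))-t\wedge\ln\frac1{|x-y|}|\le C_0$, and that $\E[(\xi_t(x)-\xi_t(y))^2]\le C_0e^t|x-y|$ when $|x-y|\le e^{-t}$. Then
\[
\P\big(|\max_B\xi_t-m_t|\ge a\big)\le Ce^{-ca}\qquad(a\ge0,\ t\ge1).
\]
\end{theorem}

In \cite{Aco} this is stated for the unit cube and large $t$. A dilation gives other cubes, and Borell's inequality covers bounded $t$.

\begin{theorem}\label{t:crit}
{\rm(\cite{DRSV1}; see \cite[Theorem 2.1]{MRV}.)} In setting {\rm(S)}, the measures $(\gc t-V_t(x))e^{\gc V_t(x)-dt}dx$ converge vaguely, almost surely, to a measure $M'$ with full support and no atoms.

{\rm(\cite{DRSV2,JS,Lac4}.)} If $k$ is smooth and radial, Lemma \ref{l:crit} holds for $X=V$, with the same limit $M'$.
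\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{AGG}}]\label{t:agg}
Let $(\xi_x)$ be finitely many Bernoulli variables with means $p_x$. Suppose that each $\xi_x$ is independent of the family $(\xi_y)_{y\notin N_x}$, where $x\in N_x$. Then
\[
\Big|\P\Big(\sum_x\xi_x=0\Big)-e^{-\sum_xp_x}\Big|\le\sum_x\sum_{y\in N_x}p_xp_y+\sum_x\sum_{y\in N_x\setminus\{x\}}\E[\xi_x\xi_y].
\]
\end{theorem}

\begin{lemma}\label{l:cov}
In both settings the following hold, uniformly for points in a compact subset of $D$ and for large scales.

{\rm(i)} $\Cov(X_s(x),X_{s'}(y))=s\wedge s'\wedge\ln\frac1{|x-y|}+O(1)$. The same estimate holds between any two of the fields $V_s$, $\rho_s*V$ and $\rho_s*V_s$.

{\rm(ii)} For every $\epsilon>0$ there is $n_0$ such that $|\Cov(X_s(x)-X_{s'}(x),X_j(z))|\le\epsilon$ whenever $s,s'\ge r+n_0$ and $j\wedge\ln\frac1{|x-z|}\le r+1$.
\end{lemma}

\begin{proof}
In (S), (i) follows from the assumptions on $k$, and the covariance in (ii) vanishes for $n_0\ge1$.

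In (M), the function $\rho_j*\ln\frac1{|\cdot|}$ equals $j\wedge\ln\frac1{|\cdot|}+O(1)$, and its gradient is $O(e^j\wedge|\cdot|^{-1})$. Convolving once more, at the finer of the two scales, gives (i). The mixed cases are obtained in the same way.

For (ii), the covariance is $\int(\rho_s-\rho_{s'})(x-x')\,q(x')\,dx'$, where $q(x')=\int K(x',v)\rho_j(z-v)\,dv$. Since $\rho_s-\rho_{s'}$ has integral zero, this is at most $C$ times the oscillation of $q$ on the ball of radius $Ce^{-r-n_0}$ around $x$. On this ball the logarithmic part of $q$ has gradient $O(e^r)$, so it oscillates by $O(e^{-n_0})$. The part coming from $L$ has small oscillation by uniform continuity.
\end{proof}

The last lemma is of Bramson's type \cite{Bra}; we include a short proof. Recall that $g_T(s)=(s\wedge(T-s))^{1/8}$.

\begin{lemma}\label{l:ballot}
Let $w$ be a Brownian bridge from $a\ge0$ to $b\ge0$ on $[0,T]$, with $T\ge1$.

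{\rm(i)} $\P(w\ge-g_T)\le C(1+a)(1+b)/T$.

{\rm(ii)} If $a=b$ and $J\ge1$, then
\[
\P\big(w\ge-g_T,\ w_s\le a+g_T(s)\text{ for some }s\in[J,T-J]\big)\le C_aJ^{-1/16}/T .
\]
\end{lemma}

\begin{proof}
Let $\omega(s)=(1+s)^{1/8}-1$ and $\bar g(s)=2(\omega(s)+\omega(T-s)-\omega(T))$. This function is concave and vanishes at $0$ and $T$. It satisfies
\[
g_T-2\le\bar g\le2g_T,\qquad\int_0^T|\bar g''(s)|\sqrt{s\wedge(T-s)}\,ds\le C .
\]
On $\{w\ge-g_T\}$, the path $\tilde w=w+\bar g+2$ is nonnegative. By the Cameron--Martin formula, the density of its law with respect to the bridge from $a+2$ to $b+2$ is at most $\exp\int|\bar g''|(\tilde w-l)$, where $l$ is the affine interpolation of the endpoints.

This last bridge stays positive with probability at most $2(a+2)(b+2)/T$. Conditioned on doing so, it is a three dimensional Bessel bridge. It can then be written $|\mathbf v_s+\mathbf B_s|$, where $\mathbf B$ is a standard three dimensional Brownian bridge and $\mathbf v$ is an independent affine path whose endpoints have norms $a+2$ and $b+2$. Thus $\tilde w-l\le|\mathbf B|$. By Jensen's inequality, $\E\exp(2\int|\bar g''||\mathbf B|)\le C$. This proves (i).

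On the event in (ii), $|\mathbf B_s|\le2a+4+3g_T(s)$ for some $s\in[J,T-J]$. Let $1\le n\le T/2$. The oscillation of $\mathbf B$ on $[n,n+1]$ exceeds $n^{1/8}$ with probability at most $Ce^{-cn^{1/4}}$. Also $\P(|\mathbf B_n|\le C_an^{1/8})\le C_an^{-9/8}$. Summing over $n\ge\lfloor J\rfloor$, and treating the other half of $[0,T]$ by symmetry, gives the bound $C_aJ^{-1/8}$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\end{document}
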